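\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\oscr}{\mathscr{O}}
\newcommand{\FL}{\mathrm{FL}}
\newcommand{\ket}{\mathrm{k\acute{e}t}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\naive}{\mathrm{naive}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
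\newcommand{\sG}{\mathscr{G}}
\newcommand{\sK}{\mathscr{K}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\Rlim}{Rlim}

\title{Higher Hida theory on arbitrary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every Shimura variety and every prime $p$ at which the group is quasi-split, we construct perfect complexes over the Iwasawa algebra which interpolate the ordinary part of coherent cohomology in all degrees and all weights. We also construct a perfect pairing which interpolates Serre duality. No integral model is used.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Hida theory \cite{Hida} puts ordinary modular forms in $p$-adic families. Boxer and Pilloni \cite{BP1} showed that the degree $1$ coherent cohomology of the modular curve varies in families as well. They obtain two modules over the Iwasawa algebra, in perfect duality, which specialize to the ordinary parts of $\HH^0(\omega^k)$ and $\HH^1(\omega^{2-k}(-D))$ for $k\geq 3$. They predict that Hida and Coleman theories exist in every degree on every Shimura variety.

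The finite slope theory, in which $p$ is inverted, was developed in great generality in \cite{BP2}. The theory over the Iwasawa algebra has been constructed for particular groups, notably for $\mathrm{GSp}_4$ \cite{Pilloni,BCGP}, for Siegel varieties \cite{BP3}, and for Hilbert varieties at totally split primes \cite{Grossi}. These constructions use integral models and Igusa towers on them. Such tools are not available for a general Shimura variety at a general prime.

In this paper we construct higher Hida theory for all Shimura varieties, at all primes where the group is quasi-split. The variety may be non-compact or of exceptional type, and the prime may be ramified or equal to $2$.

We now state the results. Let $G$ be the group of a Shimura datum of dimension $d$. As usual we assume that the centre of $G$ contains no nontrivial $\qq$-anisotropic $\mathbb{R}$-split torus, which one arranges by dividing by the largest such torus. Suppose that $G_{\qq_p}$ is quasi-split, with Borel subgroup $B=TN$. Let $E/\qq_p$ be a finite extension which splits $G$ and contains the reflex field, and let $C$ be its completed algebraic closure. Let $T_0$ be the maximal compact subgroup of $T(\qq_p)$ and put $\Lambda=O_E[[T_0]]$. Each $\nu\in X^\star(T)$ defines a morphism $\Lambda\to O_E$.

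Let $\Phi^+$ be the set of positive roots, $\rho$ their half sum and $W$ the absolute Weyl group. Let $M$ be the standard Levi subgroup defined by the Hodge cocharacter, $w_{0,M}$ its longest Weyl element, and ${}^MW=\{w\in W: w^{-1}\Phi_M^+\subset\Phi^+\}$. Fix a strictly dominant cocharacter $\xi$ of $T$ defined over $\qq_p$, and put $t=\xi(p)$.

Let $S$ be a smooth projective toroidal compactification over $C$, with boundary $D$, of the Shimura variety of level $K^pK_1$. Here $K^p$ is neat and $K_1$ is the Iwahori-type subgroup of Section~\ref{sec-setup}. An $M$-dominant weight $\kappa$ defines an automorphic vector bundle $V_\kappa$ on $S$, normalized as in \cite{BP2}. We let $\cV_\kappa$ denote either $V_\kappa$ (the usual theory) or $V_\kappa(-D)$ (the cuspidal theory), and we put $\cV_\kappa^{\mathbf D}=\cV_\kappa^\vee\otimes\Omega^d_S$. Set
\[
\lambda=w_{0,M}(\kappa+\rho),\qquad W(\kappa)=\{w\in W: w^{-1}\lambda\text{ is antidominant}\},\qquad \nu=w^{-1}\lambda+\rho\quad(w\in W(\kappa)).
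\]
The set $W(\kappa)$ is contained in ${}^MW$, and it has one element exactly when $\kappa+\rho$ is regular. The weight $\nu$ does not depend on $w\in W(\kappa)$. Let $U_p=p^{-\langle\nu,\xi\rangle}[K_1tK_1]$ act on $\HH^\ast(S,\cV_\kappa)$, and let its transpose $U_p^t$ act on $\HH^\ast(S,\cV_\kappa^{\mathbf D})$. We will see that their slopes are nonnegative. We write $e$ for the projection to the slope $0$ part.

\begin{thm}\label{thm-main}
For each $w\in{}^MW$ there are perfect complexes of $\Lambda$-modules $\cM_w$ and $\cN_w$, on which $U_p$ (resp.\ $U_p^t$) and the Hecke operators away from $p$ act, with the following properties.
\begin{enumerate}
\item If $W(\kappa)=\{w\}$, there are canonical Hecke-equivariant isomorphisms, for all $i$,
\[
\HH^i(\cM_w\otimes^L_{\Lambda,\nu}C)=e\HH^i(S,\cV_\kappa),\qquad \HH^i(\cN_w\otimes^L_{\Lambda,\nu}C)=e\HH^i(S,\cV^{\mathbf D}_\kappa).
\]
\item For arbitrary $\kappa$, there is a Hecke-equivariant spectral sequence converging to $e\HH^\ast(S,\cV_\kappa)$ whose first page in total degree $i$ is $\bigoplus_{w\in W(\kappa)}\HH^i(\cM_w\otimes^L_{\Lambda,\nu}C)$. The same holds for the $\cN_w$ and $\cV_\kappa^{\mathbf D}$.
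\item There is a perfect pairing $\cM_w\otimes^L_\Lambda\cN_w\to\Lambda[-d]$ for which each Hecke operator is adjoint to its transpose. In the situation of $(1)$ it specializes to Serre duality, up to sign and a nonzero constant depending only on $G$.
\end{enumerate}
\end{thm}

There is also a control theorem with torsion coefficients. Let $X\to S$ be the bundle of flag varieties of $M$. It carries a line bundle $L_\chi$ for each $\chi\in X^\star(T)$, and the Hodge--Tate period map defines an $\oscr^+$-lattice $L_\chi^+\subset L_\chi$.

\begin{thm}[Integral control]\label{thm-integral}
Let $w\in{}^MW$ and let $\nu$ be strictly antidominant. For every $n\geq1$ there is a canonical Hecke-equivariant almost isomorphism
\[
\cM_w\otimes^L_{\Lambda,\nu}O_C/p^n\simeq e\RG(X_\ket,L^+_{w\nu}/p^n)[d-\ell(w)].
\]
Here $e$ inverts the operator $p^{-\langle\nu,\xi\rangle}[K_1tK_1]$. In the cuspidal theory, $L^+_{w\nu}/p^n$ is extended by zero from the complement of the boundary.
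\end{thm}

For the modular curve and the sheaf $\omega^k$, Theorem~\ref{thm-main}(1) applies when $k\neq1$. Theorem~\ref{thm-integral} applies when $k\geq3$ or $k\leq-1$, which is the range of \cite{BP1}. In Section~\ref{sec-curve} we check that in this case our complexes are projective modules, and that their specializations give the lattices of \cite{BP1}, up to homothety, after extension of scalars to $O_C$.

Two features of \cite{BP1} are \emph{not} obtained here in general. First, we do not bound the amplitude of $\cM_w$. One expects, as in \cite{BP3,Grossi}, amplitude $[0,\ell(w)]$ in the cuspidal theory and $[\ell(w),d]$ in the usual one. Second, our comparisons are made over $C$ and $O_C$, and the integral structure is that of $\oscr^+$. We compare it with the cohomology of an integral model only for the modular curve.

Up to a shift, $\cM_w$ is the ordinary part of $\Lambda$-adic \emph{\'etale} cohomology with support in the preimage, under the period map, of the tube of a Bruhat cell. The main point is a finiteness and primitive comparison theorem for this local cohomology (Theorem~\ref{thm-modp}). Modulo $p$, every $L_\chi^+$ is trivial along the tube, and a suitable $\chi$ makes all other cells non-ordinary. The local cohomology therefore becomes the cohomology of a proper variety. To reach coherent cohomology, we show that exactly one graded piece of the Hodge--Tate filtration has an ordinary part (Theorem~\ref{thm-slopes}).

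Several ideas come from earlier work. Local cohomology along Bruhat strata is the basis of \cite{BP2}, and these strata were applied to torsion \'etale cohomology in \cite{CG+}. The slope inequality in Theorem~\ref{thm-slopes} is a form of a conjecture of \cite[\S5.9]{BP2}, established for Siegel varieties in \cite{BP3}. The Frobenius argument in Theorem~\ref{thm-modp} is adapted from Scholze \cite{S1}, and the independence of the level is due to Hida. The relation between $\Lambda$-adic \'etale cohomology and Hida families goes back to Ohta \cite{Ohta}. For Siegel varieties, a comparison of ordinary completed cohomology with the theory of \cite{BP3} has been announced by Caraiani, Newton and Rodr\'iguez Camargo. Here we use such a comparison to define the theory.

\section{Preliminaries}

We normalize the valuation of $C$ by $v(p)=1$, and ``almost'' refers to the maximal ideal of $O_C$. Tate twists are trivialized except where the Galois action is used. Cones, limits and colimits of complexes are formed in derived $\infty$-categories.

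\subsection{Ordinary parts and slopes}
If $F$ is a module or a complex with an endomorphism $U$, we put $eF=F[U^{-1}]$. Suppose that $U$ has finite order on the cohomology of $eF$, and let $\mathcal S=1+U\ZZ[U]$. Then $(eF)[\mathcal S^{-1}]=0$. Since $U$ is comaximal with every element of $\mathcal S$, we get
\begin{equation}\label{eq-split}
F=eF\oplus F[\mathcal S^{-1}],
\end{equation}
and $U$ is locally nilpotent on the cohomology of the second summand. This decomposition is functorial. It is orthogonal for any pairing between two such complexes for which the two operators are adjoint. The same holds for almost modules.

\begin{lem}\label{lem-length}
The class of almost finitely generated $O_C/p$-modules is stable under subquotients and extensions. If $H$ is in this class and $U$ is an endomorphism of $H$, then so is $eH$.
\end{lem}

\begin{proof}
We use the normalized length, which is additive and gives $O_C/I$ the length $\inf v(I)$ (see \cite[\S2]{S1}). The length of a module is the supremum of the lengths of its finitely generated submodules. If $H$ is almost finitely generated, then $p^\epsilon H$ has finite length for all $\epsilon>0$. Conversely, suppose that $p^\epsilon H$ has finite length. Choose a finitely generated submodule $H_0\subset p^\epsilon H$ of colength less than $\epsilon$. Then $p^{2\epsilon}H\subset H_0$. So the class consists of the $H$ for which every $p^\epsilon H$ has finite length, and the first assertion follows. Finally, $p^\epsilon eH$ is an increasing union of quotients of $p^\epsilon H$, so its length is finite.
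\end{proof}

We say that a $C[U]$-module $H$ has \emph{slope decompositions} if for every $h\in\qq$ we can write $H=H^{\leq h}\oplus H^{>h}$ as follows. The space $H^{\leq h}$ is finite dimensional with eigenvalues of valuation at most $h$, and $U-a$ is bijective on $H^{>h}$ whenever $v(a)\leq h$. This property passes to kernels, cokernels and extensions, and $H\mapsto H^{\leq h}$ is exact. By Riesz theory it holds for the cohomology of a complex of Banach spaces with a compact endomorphism.

\subsection{The cohomology of $\oscr^+/p$}\label{sec-O+}
Let $Y$ be a smooth projective variety of pure dimension $r$ over $C$, viewed as an adic space. Let $D$ be a simple normal crossings divisor and $j:Y\setminus D\to Y$ the inclusion. We use the Kummer \'etale site of \cite{DLLZ1}, and we write $\sF_c=j_!j^\star\sF$. Let $\sE$ be a finite locally free $\oscr^+/p^n$-module on $Y_\et$, which we pull back to $Y_\ket$.

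\begin{prop}\label{prop-O+}\leavevmode
\begin{enumerate}
\item Let $f:(Y',D')\to(Y,D)$ be a morphism of such pairs with $f^{-1}(D)=D'$ which is an isomorphism over $Y\setminus D$. For $V\subset Y$ open, $\RG(V_\ket,\sE)\to\RG(f^{-1}(V)_\ket,f^\star\sE)$ is an almost isomorphism. The same holds for $\sE_c$.
\item If $n=1$, the modules $\HH^i(Y_\ket,\sE)$ and $\HH^i(Y_\ket,\sE_c)$ are almost finitely generated.
\item If $n=1$, cup product and the \'etale trace define an almost perfect pairing
\[
\RG(Y_\ket,\sE)\otimes^L\RG(Y_\ket,(\sE^\vee)_c)\to O_C/p\,[-2r].
\]
\end{enumerate}
\end{prop}

\begin{proof}
By d\'evissage we may take $n=1$ throughout. By purity \cite[\S4.6]{DLLZ1} and the projection formula, the derived direct images of $\sE$ and $\sE_c$ on $Y_\et$ are $\mathrm{R}j_\star\F_p\otimes\sE$ and $j_!\F_p\otimes\sE$. The relative primitive comparison theorem \cite[Theorem~3.13]{S2} says that $\mathrm Rf_\star\sG\otimes\oscr^+/p\to\mathrm Rf_\star(\sG\otimes\oscr^+/p)$ is an almost isomorphism for $f$ proper and $\sG$ algebraically constructible. This gives (1), because $\mathrm Rf_\star\mathrm Rj'_\star=\mathrm Rj_\star$ and $\mathrm Rf_\star j'_!=j_!$.

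When $D$ is empty, (2) follows from two results of \cite{Z1}: the nearby cycles of $\sE$ on a formal model are almost coherent, and proper direct images preserve almost coherence. When $D$ is empty, (3) is Poincar\'e duality for $\oscr^+/p$-modules \cite[\S3.10]{Mann} (see also \cite{Z2} for $\sE=\oscr^+/p$). The choice of the trace is irrelevant, since on each connected component two traces differ by a unit.

In general, let $\sG$ be a constructible complex and $\sG^\vee=\mathrm R\underline{\mathrm{Hom}}(\sG,\F_p)$. Consider the condition that $\RG(Y,\sG^\vee\otimes\sE)$ and $\RG(Y,\sG\otimes\sE^\vee)$ have almost finitely generated cohomology and are almost dual. This condition is stable under cones. It holds for the constant sheaf on any intersection of components of $D$, by the case of an empty divisor and the compatibility of Gysin maps with traces. These sheaves resolve $j_!\F_p$, whose dual is $\mathrm Rj_\star\F_p$.
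\end{proof}

Now let $L$ be a line bundle on $Y$ with an \'etale locally free $\oscr^+$-lattice $L^+$. Let $\sK(L)$ be the derived direct image of $L\otimes\widehat\oscr$ from the pro-Kummer \'etale site to the analytic site. For $V$ quasi-compact we have $\RG(V,\sK(L))=(\Rlim_n\RG(V_\ket,L^+/p^n))[1/p]$. Put $\Omega^b=\Omega^b_Y(\log D)$. The cohomology sheaves of $\sK(L)$ are
\begin{equation}\label{eq-HT}
\underline{\HH}^b(\sK(L))=L\otimes\Omega^b(-b),
\end{equation}
compatibly with products, pull-backs and Galois actions (\cite[Proposition~3.23]{S2}, and \cite[\S2]{DLLZ2} in the logarithmic case). If we use $(L^+/p^n)_c$ instead, the right hand side is twisted by $\oscr(-D)$. To see this, resolve $j_!\ZZ$ as above and apply the non-logarithmic case to the intersections of components of $D$. Their sheaves of $b$-forms resolve $\Omega^b(-D)$.

\section{The correspondence $U_p$}

\subsection{Shimura varieties and the period map}\label{sec-setup}
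Fix a split reductive model of $G_E$ over $O_E$ in which $T_E$ extends to a maximal torus. Let $\bar B=T\bar N$ be the opposite Borel. For $m\geq1$, let $N_m$, $\bar N_m$ and $T_m$ be the subgroups of $N(\qq_p)$, $\bar N(\qq_p)$ and $T_0$ formed by the elements of $G(O_E)$ congruent to $1$ modulo $p^m$. For $a,b\geq1$ put
\[
K_{a,b}=\bar N_aT_0N_b=\{g\in G(\qq_p)\cap G(O_E): g\in B\bmod p^a,\ g\in\bar B\bmod p^b\}.
\]
We write $K_m=K_{m,m}$. Reduction modulo $p^m$ defines a surjection $K_m\to T_0/T_m$. Its kernel for $m=1$ is $\Gamma=\bar N_1T_1N_1$. We have $tN_bt^{-1}\subset N_{b+1}$ and $t^{-1}\bar N_at\subset\bar N_{a+1}$.

For a level $K$ at $p$ and a projective cone decomposition $\Sigma$, let $S_{K,\Sigma}$ be the toroidal compactification of level $K^pK$. It carries the canonical extension of the automorphic $M$-torsor \cite{Harris}. Let $X_{K,\Sigma}\to S_{K,\Sigma}$ be the associated bundle of flag varieties of $M$. It has dimension $r=|\Phi^+|$, and we again write $D$ for its boundary. For fixed $\Sigma$ the maps changing the level are finite Kummer \'etale. The smooth $\Sigma$ are cofinal, and $G(\qq_p)$ acts on the right on the tower of all the $X_{K,\Sigma}$.

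Let $\FL=B\backslash G$. For $\chi\in X^\star(T)$, let $\cL_\chi$ be the line bundle whose sections are the functions with $f(bg)=\chi(b)f(g)$. The group acts on sections by $(gf)(x)=f(xg)$. The same recipe for $M$ defines line bundles $L_\chi$ on $X_{K,\Sigma}$.

We use the following result, valid for all Shimura varieties (\cite[\S4.4]{BP2}, \cite[\S4]{RC}, based on \cite{DLLZ2}). On $\lim_KS_{K,\Sigma}$ there is a Hecke- and Galois-equivariant Hodge--Tate period map to $MB\backslash G$. It pulls back the tautological $M$-torsor to the automorphic one, up to a cyclotomic twist through the centre of $M$. On flag bundles we obtain a map and isomorphisms
\[
\pi:\lim_KX_{K,\Sigma}\to\FL,\qquad \pi^\star\cL_\chi=L_\chi\otimes\widehat\oscr.
\]
They are $G(\qq_p)$-equivariant and invariant under the Hecke correspondences away from $p$. The map $\pi$ is also Galois-equivariant. A $K$-stable subset of $\FL$ defines a subset of $X_{K,\Sigma}$, which we denote by the same letter.

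The integral model of $\FL$ gives a lattice $\cL_\chi^+$, and hence a lattice $L_\chi^+$ for $K\subset K_1$. The latter is \'etale locally free. Indeed, a local generator of $L_\chi$ differs from a generator of $\pi^\star\cL_\chi^+$ by a unit $u$ at infinite level, and $|u|$ is $K$-invariant. In an \'etale neighbourhood of a given geometric point there is a unit with the same absolute value as $u$ at that point. The locus where the two absolute values agree is open.

Put $\Psi=\Phi_M^+\cup-(\Phi^+\setminus\Phi_M^+)$, and let $\rho_\Psi=-w_{0,M}\rho$ be its half sum. It contains exactly one of each pair of opposite roots. For $I\subset\Psi$ put $\alpha_I=\sum_{\alpha\in I}\alpha$. Let $X=X_{K_1,\Sigma}$ with $\Sigma$ smooth. By the Kodaira--Spencer isomorphism, $\Omega^1_X(\log D)$ has a Hecke-equivariant filtration with graded pieces $L_\alpha$ for $\alpha\in\Psi$. So $\Omega^b$ has graded pieces $L_{\alpha_I}$ with $|I|=b$. By the Borel--Weil theorem on the fibres, for $\kappa$ and $\lambda$ as in the introduction,
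\begin{equation}\label{eq-BW}
\RG(S,V_\kappa)=\RG(X,L_{\lambda+\rho_\Psi}),
\end{equation}
and likewise after twisting by $-D$.

\subsection{Dynamics on the flag variety}
Choose an antidominant weight $\eta$ such that the integers $c(w)=\langle\eta,w\xi\rangle$, for $w\in W$, are distinct. This is possible because the $w\xi$ are distinct. Choose a right representation of $G$ over $O_E$ with a primitive vector $u_\eta$ on which $B$ acts through $\eta$. We use the coordinates of $u_\eta g$ as homogeneous coordinates of $x=Bg\in\FL$. Write $x=\sum x_c$, where $t$ acts on $x_c$ by $p^c$. The group $\bar N$ raises the degree $c$, the group $N$ lowers it, and $u_\eta w$ has degree $c(w)$.

Let $\spe$ be the specialization map from the adic space $\FL$ to its special fibre. Using the maximum norm on coordinates, define
\[
\cU_c=\{x:|x_{\leq c}|=|x|\},\qquad Z_w=\cU_{c(w)}\setminus\cU_{c(w)-1},\qquad \Omega_w=\spe^{-1}(B\backslash B\bar Nw).
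\]
The $\cU_c$ form an increasing family of quasi-compact opens. By the Bruhat decomposition, the $Z_w=\spe^{-1}(B\backslash Bw\bar B)$ partition $\FL$, and $Z_w$ is closed in the polydisc $\Omega_w$. Let $s_w$ be the section of $\cL_\chi$ over $B\backslash B\bar Nw$ defined by $s_w(b\bar nw)=\chi(b)$. Put $h(\chi)=\min_{w\in W}\langle\chi,w\xi\rangle$.

\begin{lem}\label{lem-dyn}\leavevmode
\begin{enumerate}
\item The sets $\cU_c$, $Z_w$ and $\Omega_w$ are $K_1$-stable. The set $\cU_ct$ is contained in a $K_1$-stable quasi-compact open whose closure lies in $\cU_c$.
\item The section $s_w$ generates $\cL_\chi^+$ over $\Omega_w$. We have $ts_w=p^{\langle\chi,w\xi\rangle}s_w$, and $ks_w\equiv(w^{-1}\chi)(k)s_w$ modulo $p^m$ for $k\in K_m$.
\item The operator $p^{-h(\chi)}t$ preserves $\cL_\chi^+$ on all of $\FL$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $K_m$ acts modulo $p^m$ through $T$. This gives the stability in (1), and the required open is $\{|x_{>c}|\leq|p||x_{\leq c}|\}$. It also gives (2), because $s_w$ is a generator over the integral model of $B\backslash B\bar Nw$ and an eigenvector for $T$ of weight $w^{-1}\chi$.

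For (3), let $R$ be a valuation ring over $O_E$ in which $p\neq0$, and let $g\in G(R)$. Write $gt=bg'$ with $g'\in G(R)$ and $b$ a point of $B$ over the fraction field. Then $(tf)(g)=\chi(b)f(g')$. Now $\chi(b)$ is an eigenvalue of $b=gtg'^{-1}$ on a Weyl module with extremal weight $\chi$, and $p^{-h(\chi)}t$ is integral on this module. Hence $p^{-h(\chi)}\chi(b)\in R$.
\end{proof}

\subsection{Cohomology with support}
From now on we fix either the usual or the cuspidal theory and omit it from the notation. In the cuspidal theory, every torsion sheaf $\sF$ is replaced by $\sF_c$ and every vector bundle is twisted by $-D$. For $K\subset K_1$ open and $\sF$ a torsion sheaf on the tower, put
\[
\RG(K,\sF)=\colim_\Sigma\RG\big((X_{K,\Sigma})_\ket,\sF\big),\qquad \RG_w(K,\sF)=\colim_\Sigma\RG_{Z_w}\big((X_{K,\Sigma})_\ket,\sF\big).
\]
Cohomology with support in $Z_w$ is the fibre of the restriction from $\cU_{c(w)}$ to $\cU_{c(w)-1}$. By excision it depends only on $\sF|_{\Omega_w}$. These functors have finite cohomological dimension, and $\RG(K,\sF)$ has a finite filtration with graded pieces $\RG_w(K,\sF)$ for $w\in W$. For $\sF=L_\chi^+/p^n$, the transition maps between smooth $\Sigma$ are almost isomorphisms by Proposition~\ref{prop-O+}(1).

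There are pull-back and trace maps for changes of level. By Lemma~\ref{lem-dyn}(1), the set $Z_wt^{-1}\cap Z_w$ is open in $Z_wt^{-1}$ and closed in $Z_w$. Suppose we are given an equivariant map $t^\star\sF\to\sF$ over $\Omega_w\cap\Omega_wt^{-1}$. Pulling back by $t$, restricting, and enlarging the support then defines
\[
t:\RG_w(K\cap t^{-1}Kt,\sF)\to\RG_w(K\cap tKt^{-1},\sF),
\]
which is compatible with pull-backs and traces. The operator $U=[KtK]$ is the composite of pull-back, $t$ and trace. It is defined in the same way on $\RG(K,\sF)$. We use three kinds of coefficients.
\begin{enumerate}
\item Finite $T_0/T_m$-modules $A$, viewed as local systems for $K\subset K_m$, with trivial action of $t$.
\item The sheaves $A\otimes_{O_E}\oscr^+$ and the quotients of $\oscr^{\flat+}$, with the natural action of $t$.
\item The sheaves $L_\chi^+/p^n$. Here we use $p^{-\langle\chi,w\xi\rangle}t$ on $\RG_w$ and $p^{-h(\chi)}t$ on $\RG$, as allowed by Lemma~\ref{lem-dyn}.
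\end{enumerate}
The Hecke correspondences away from $p$ commute with all the constructions below.

\begin{lem}\label{lem-level}
For $\sF$ defined at level $K_{a,b}$, the pull-back $e\RG_w(K_{a,b},\sF)\to e\RG_w(K_{a+1,b},\sF)$ and the trace $e\RG_w(K_{a,b+1},\sF)\to e\RG_w(K_{a,b},\sF)$ are isomorphisms.
\end{lem}

\begin{proof}
Put $K=K_{a,b}$, $K'=K_{a+1,b}$ and $K''=K_{a,b+1}$. We have
\[
K\cap tKt^{-1}=K\cap tK't^{-1}=K''\cap tKt^{-1}=\bar N_aT_0(tN_bt^{-1}).
\]
Call this group $J$. Then $K=K'J$ and $tKt^{-1}=J\,(tK''t^{-1})$. By the Mackey formula, the composites of $[KtK']$ with the pull-back, in either order, are the operators $U$ at levels $K$ and $K'$. Likewise the composites of $[K''tK]$ with the trace are the operators $U$ at levels $K$ and $K''$.
\end{proof}

\section{Higher Hida theory}

In this section $w$ is any element of $W$.

\subsection{The mod $p$ theory}

\begin{prop}\label{prop-global}
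If $w^{-1}\chi$ is strictly antidominant and $K\in\{K_1,\Gamma\}$, then
\[
e\RG(K,L_\chi^+/p^n)=e\RG_w(K,L_\chi^+/p^n).
\]
\end{prop}

\begin{proof}
On the graded piece indexed by $w'$, the global operator induces $p^{\langle\chi,w'\xi\rangle-h(\chi)}U$. The exponent is zero for $w'=w$. It is positive for $w'\neq w$, and then the operator is nilpotent.
\end{proof}

\begin{thm}\label{thm-modp}
The complex $e\RG_w(\Gamma,\F_p)$ has finite cohomology, and the map
\[
e\RG_w(\Gamma,\F_p)\otimes O_C/p\to e\RG_w(\Gamma,\oscr^+/p)
\]
is an almost isomorphism.
\end{thm}

\begin{proof}
Write $F=e\RG_w(\Gamma,-)$. This is an exact functor. Choose $\chi$ with $w^{-1}\chi$ strictly antidominant. By Lemma~\ref{lem-dyn}(2), the section $s_w$ identifies $\oscr^+/p$ with $L_\chi^+/p$ over $\Omega_w$, equivariantly for $\Gamma$ and $t$. So $F(\oscr^+/p)=e\RG(\Gamma,L_\chi^+/p)$ by Proposition~\ref{prop-global}. Its cohomology is almost finitely generated by Proposition~\ref{prop-O+}(2) and Lemma~\ref{lem-length}.

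Let $\varpi\in C^\flat$ satisfy $|\varpi|=|p|$, so that $\oscr^{\flat+}/\varpi=\oscr^+/p$. Put $P=\Rlim_kF(\oscr^{\flat+}/\varpi^k)$. This complex is derived $\varpi$-complete, and $P/\varpi^k=F(\oscr^{\flat+}/\varpi^k)$. The Frobenius isomorphisms $\oscr^{\flat+}/\varpi^k\to\oscr^{\flat+}/\varpi^{pk}$ give a semilinear automorphism $\varphi$ of $P$.

Let $H=\HH^i(P)$. The module $H/\varpi$ embeds in $\HH^i(P/\varpi)$, so it is almost finitely generated. Hence there is a finitely generated submodule $H_0\subset H$ such that $Q=H/H_0$ satisfies $\varpi^{1/p}Q=\varpi Q$. The module $\varpi^{1/p}Q$ is derived complete and divisible by $\varpi^{1-1/p}$, so it vanishes. Thus
\begin{equation}\label{eq-fg}
\varpi^{1/p}H\subset H_0.
\end{equation}
In particular $H[1/\varpi]$ is finite dimensional over $C^\flat$.

We now use Artin--Schreier theory. On stalks one checks that $\varphi-1$ is surjective on $\oscr^{\flat+}/\varpi^k$ with kernel $\F_p$. So $F(\F_p)$ is the fibre of $\varphi-1$ on $P$. One checks in the same way that
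\[
\varphi-1:\varpi^{-k}\oscr^{\flat+}/\oscr^{\flat+}\to\varpi^{-pk}\oscr^{\flat+}/\oscr^{\flat+}
\]
is an isomorphism. So $\varphi-1$ is invertible on the cone of $P\to P[1/\varpi]$, which is $\colim_kF(\varpi^{-k}\oscr^{\flat+}/\oscr^{\flat+})$. Hence $F(\F_p)$ is also the fibre of $\varphi-1$ on $P[1/\varpi]$.

Since $C^\flat$ is algebraically closed, $H[1/\varpi]$ has a basis fixed by $\varphi$, and $\varphi-1$ is surjective on it. This holds in every degree. Therefore $\HH^i(F(\F_p))$ is finite, and $\HH^i(F(\F_p))\otimes O_{C^\flat}\to H$ is injective with torsion cokernel. By \eqref{eq-fg} the cokernel is killed by some $\varpi^k$. It carries the semilinear bijection $\varphi$, so it is killed by $\varpi^{k/p^m}$ for all $m$. Thus $F(\F_p)\otimes O_{C^\flat}\to P$ is an almost isomorphism, and we reduce modulo $\varpi$.
\end{proof}

\subsection{The $p$-adic theory}
Let $\Lambda_m=(O_E/p^m)[T_0/T_m]$, so that $\Lambda=\lim\Lambda_m$. For a finite $\Lambda_m$-module $A$ put $F_m(A)=e\RG_w(K_m,A)$. Lemma~\ref{lem-level}, applied through the level $K_{m+1,m}$, identifies $F_{m+1}(A)$ with $F_m(A)$. We obtain maps $F_{m+1}(\Lambda_{m+1})\to F_m(\Lambda_m)$, and we define
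\[
\cH_w=\Rlim_mF_m(\Lambda_m).
\]

\begin{thm}\label{thm-perfect}
The complex $\cH_w$ is perfect over $\Lambda$, and $\cH_w\otimes^L_\Lambda\Lambda_m=F_m(\Lambda_m)$. For every $\nu\in X^\star(T)$ there are almost isomorphisms, compatible as $n$ varies,
\[
\cH_w\otimes^L_{\Lambda,\nu}O_C/p^n\simeq e\RG_w(K_1,L^+_{w\nu}/p^n).
\]
\end{thm}

\begin{proof}
The functor $F_m$ has finite cohomological dimension. Resolving $A$ by finite free modules therefore gives $F_m(\Lambda_m)\otimes^L_{\Lambda_m}A=F_m(A)$. By Shapiro's lemma, $F_1(\Lambda_1)=e\RG_w(\Gamma,\F_p)\otimes O_E/p$, which has finite cohomology by Theorem~\ref{thm-modp}.

Every residue field $k$ of $\Lambda$ is a quotient of $\Lambda_1$. So $F_m(\Lambda_m)\otimes^Lk=F_1(k)$ is bounded, with finite cohomology independent of $m$. Hence $F_m(\Lambda_m)$ is represented by a bounded minimal complex of finite projective $\Lambda_m$-modules. These minimal complexes are compatible under reduction, and their limit represents $\cH_w$. This proves the first assertion.

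The natural map $F_m(A)\otimes_{O_E}O_C\to e\RG_w(K_m,A\otimes_{O_E}\oscr^+)$ is an almost isomorphism for $A=\Lambda_1$, by Theorem~\ref{thm-modp} and Lemma~\ref{lem-level}. It is then an almost isomorphism for all finite $\Lambda_1$-modules by resolution, and for all $A$ by d\'evissage. Take $m=n$ and $A=O_E/p^n$ with the action of $T_0$ through $\nu$. By Lemma~\ref{lem-dyn}(2), the section $s_w$ identifies $A\otimes\oscr^+$ with $L_{w\nu}^+/p^n$ over $\Omega_w$, equivariantly for $K_n$ and $t$. We return to level $K_1$ by Lemma~\ref{lem-level}.
\end{proof}

For $w\in{}^MW$ we define $\cM_w=\cH_w[d-\ell(w)]$. Theorem~\ref{thm-integral} follows from Theorem~\ref{thm-perfect}, Proposition~\ref{prop-global} and Proposition~\ref{prop-O+}(1).

\begin{rem}
By construction, Hida's ordinary $\Lambda$-adic \'etale cohomology of $X\setminus D$ (with compact support in the cuspidal theory) has a finite filtration whose graded pieces are the $\cH_w$.
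\end{rem}

\subsection{Duality}\label{sec-dual}
All of the above has a mirror image, which we indicate by a superscript $-$. We keep $\FL$, $X$, $\Omega_w$ and $s_w$, but we replace $\xi$ by $-\xi$ and exchange the roles of $N$ and $\bar N$ in the level groups. Thus
\[
\cU_c^-=\{x:|x_{\geq c}|=|x|\},\qquad Z_w^-=\cU^-_{c(w)}\setminus\cU^-_{c(w)+1}=\spe^{-1}(B\backslash BwB),\qquad U^-=[Kt^{-1}K].
\]
In Lemma~\ref{lem-level}, the roles of $a$ and $b$ are exchanged. We make two further conventions. The mirror theory is cuspidal if the direct theory is usual, and conversely. The group $K_m$ acts on $\Lambda_m$ through the inverse of the tautological character. We get a perfect complex $\cH_w^-$, whose specialization at $\nu$ is computed by the sheaves $L^+_{-w\nu}/p^n$.

\begin{thm}\label{thm-dual}
There is a perfect pairing $\cH_w\otimes^L_\Lambda\cH_w^-\to\Lambda[-2r]$ for which $U$ and $U^-$ are adjoint.
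\end{thm}

\begin{proof}
The set $Z_w\cap Z_w^-=\spe^{-1}(w)$ is closed. For $a,b\geq m$, cup product and the trace on compactly supported cohomology give
\[
\RG_w(K_{a,b},\Lambda_m)\otimes^L_{\Lambda_m}\RG_w^-(K_{a,b},\Lambda_m)\to\RG_c(X_{K_{a,b},\Sigma}\setminus D,\Lambda_m)\to\Lambda_m[-2r].
\]
For these pairings, pull-backs are adjoint to traces.

Put $c=c(w)$, and suppose that $x\in Z_w^-$ and $xt\in Z_w$. Then $|x_{>c}|<|x_c|$ and $|(xt)_{<c}|<|(xt)_c|$. Since $t$ multiplies $x_{c'}$ by $p^{c'}$, both $x$ and $xt$ lie in $\spe^{-1}(w)$. It follows that $\langle tf,g\rangle$ and $\langle f,t^{-1}g\rangle$ are both the trace of the cup product of $t^\star f$ and $g$, supported in the closed set $Z_wt^{-1}\cap Z_w^-$. Hence $U$ and $U^-$ are adjoint. The same holds for a Hecke operator away from $p$ and its transpose.

We restrict the pairings to the ordinary summands of \eqref{eq-split}. The isomorphisms of Lemma~\ref{lem-level} for the two theories are adjoint to each other, so the restricted pairings are compatible as $m$ varies. Their limit is the required pairing.

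By Nakayama's and Shapiro's lemmas, it suffices to show that $e\RG_w(\Gamma,\F_p)$ and $e\RG_w^-(\Gamma,\F_p)$ are in perfect duality. We may check this on almost modules after tensoring with $O_C/p$. Choose $\chi$ with $w^{-1}\chi$ strictly antidominant. By Theorem~\ref{thm-modp}, Proposition~\ref{prop-global} and their mirror images, the two complexes become
\[
e\RG(\Gamma,L_\chi^+/p)\quad\text{and}\quad e\RG(\Gamma,L_{-\chi}^+/p).
\]
These identifications pass through cohomology with support in the closed sets $\FL\setminus\cU_{c-1}$ and $\FL\setminus\cU_{c+1}^-$, which maps to both the local and the global cohomology. The two closed sets meet in $\spe^{-1}(w)$, so the local pairing agrees with the global one. The global pairing is almost perfect by Proposition~\ref{prop-O+}(3). It remains so on ordinary parts, because \eqref{eq-split} is orthogonal.
\end{proof}

For $w\in{}^MW$ we define $\cN_w=\cH_w^-[2r-2d+\ell(w)]$. Theorem~\ref{thm-dual} gives a perfect pairing $\cM_w\otimes^L_\Lambda\cN_w\to\Lambda[-d]$.

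\section{Higher Coleman theory and the control theorem}

We fix $w\in W$ and work on $X=X_{K_1,\Sigma}$ with $\Sigma$ smooth. For a Hecke-equivariant vector bundle $L$, let $\HH_w^i(L)$ be its coherent cohomology with support in $Z_w$. In this section slopes are those of the unnormalized operator $U^{\naive}=[K_1tK_1]$. Every statement also holds in the mirror theory.

\subsection{The $U_p$-operator and the Hodge--Tate spectral sequence}
Let $p_1,p_2:Y\to X$ be a smooth toroidal model of the correspondence, where $p_1$ is the projection and $p_2$ is given by $t$. These maps are log \'etale. The higher direct images of $\oscr_Y$ and $\oscr_Y(-D)$ under $p_1$ vanish \cite{Harris}. The operator $U^{\naive}$ is the composite of $p_2^\star$, the isomorphism $p_2^\star L=p_1^\star L$, and the trace of $p_1$.

\begin{lem}\label{lem-compact}
The modules $\HH_w^i(L)$ have slope decompositions. If $L$ is defined over $E$, then so is $\HH_w^i(L)^{\leq h}$.
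\end{lem}

\begin{proof}
By the long exact sequence, it suffices to treat $\RG(\cU_c,L)$. The open $\cU_c$ is defined over $E$, and a finite affinoid cover gives a \v Cech complex of Banach spaces. Quasi-isomorphisms between such complexes are homotopy equivalences, so $U^{\naive}$ is represented by a continuous endomorphism (compare \cite[\S5]{BP1}). By Lemma~\ref{lem-dyn}(1), it factors through restriction to a quasi-compact open whose closure lies in $\cU_c$. This restriction is compact because $X$ is proper. All of this is compatible with extension of scalars from $E$ to $C$.
\end{proof}

For $\chi\in X^\star(T)$ put $P_w(\chi)=\Rlim_n\RG_w(K_1,L_\chi^+/p^n)$. On $P_w(\chi)[1/p]$ we have $U^{\naive}=p^{\langle\chi,w\xi\rangle}U$.

\begin{prop}\label{prop-ss}
There is a Hecke-equivariant spectral sequence
\[
E_2^{a,b}=\HH_w^a(L_\chi\otimes\Omega^b)(-b)\ \Longrightarrow\ \HH^{a+b}(P_w(\chi)[1/p]).
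\]
For every $h$, its slope $\leq h$ part degenerates at $E_2$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop-O+}(1), $P_w(\chi)[1/p]$ is the cohomology of $\sK(L_\chi)$ with support in $Z_w$. The spectral sequence comes from the canonical filtration of $\sK(L_\chi)$ and from \eqref{eq-HT}. Pull-back by $p_2$ respects this filtration.

The trace is a map $\mathrm Rp_{1\star}\sK(p_1^\star L_\chi)\to\sK(L_\chi)$. The cohomology sheaves of $\sK(p_1^\star L_\chi)$ are acyclic for $p_{1\star}$, by the vanishing recalled above and the projection formula. So the trace also respects the filtration. Away from the boundary $p_1$ is finite \'etale, and the induced map on cohomology sheaves is the usual coherent trace. The target is locally free, so the two maps agree everywhere. This proves equivariance for $U^{\naive}$, and the other Hecke operators are treated in the same way.

The spectral sequence is also equivariant for the Galois group of $E$. By Lemma~\ref{lem-compact}, the slope $\leq h$ part of $E_2^{a,b}$ is a finite sum of copies of $C(-b)$. There is no nonzero $C$-linear equivariant map $C(-b)\to C(-b')$ for $b\neq b'$ \cite{Tate}. So all differentials vanish on this part.
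\end{proof}

\begin{lem}\label{lem-abut}
The slopes of $\HH^i(P_w(\chi)[1/p])$ are at least $\langle\chi,w\xi\rangle$. The part of slope $\langle\chi,w\xi\rangle$ is $\HH^i(\cH_w\otimes^L_{\Lambda,w^{-1}\chi}C)$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm-perfect} and \eqref{eq-split}, there is an almost isomorphism
\[
P_w(\chi)\simeq(\cH_w\otimes^L_{\Lambda,w^{-1}\chi}O_C)\oplus P'.
\]
Here $P'$ is derived $p$-complete and $U$ is locally nilpotent on the cohomology of $P'/p$. On the first summand $U$ is an automorphism of a perfect complex over $O_C$, so its eigenvalues are units. If $v(a)\leq0$, then $1-a^{-1}U$ is invertible on $P'/p$, hence on $P'$. So $U-a$ is invertible on $P'[1/p]$.
\end{proof}

\subsection{Slope estimates}
Let $I_w=\{\alpha\in\Psi:\langle\alpha,w\xi\rangle<0\}$. Since $\Psi$ contains exactly one of each pair of opposite roots, we have
\begin{equation}\label{eq-Iw}
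\alpha_{I_w}=\rho_\Psi-w\rho,\qquad \langle\alpha_I,w\xi\rangle\geq\langle\alpha_{I_w},w\xi\rangle+1\quad\text{for all }I\subset\Psi,\ I\neq I_w.
\end{equation}
If $w\in{}^MW$, then $|I_w|=d-\ell(w)$. In the mirror theory, $I_w^-=\Psi\setminus I_w$.

\begin{thm}\label{thm-slopes}
Let $\nu\in X^\star(T)$ be arbitrary and put $\lambda=w(\nu-\rho)$. The slopes of $\HH_w^i(L_{\lambda+\rho_\Psi})$ are at least $\langle\nu,\xi\rangle$. The part of slope $\langle\nu,\xi\rangle$ is canonically and Hecke-equivariantly isomorphic to $\HH^{i+|I_w|}(\cH_w\otimes^L_{\Lambda,\nu}C)$.
\end{thm}

\begin{proof}
For $\chi\in X^\star(T)$, write the smallest slope of $\HH_w^\ast(L_\chi)$ as $\langle\chi,w\xi\rangle+\sigma(\chi)$, with $\sigma(\chi)=\infty$ if there is no finite slope. Put $\sigma_0=\inf_\chi\sigma(\chi)$ and $\sigma_w=-\langle\alpha_{I_w},w\xi\rangle$. By Proposition~\ref{prop-ss} and Lemma~\ref{lem-abut},
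\begin{equation}\label{eq-weak}
\text{the slopes of }\HH_w^\ast(L_\chi\otimes\Omega^b)\text{ are at least }\langle\chi,w\xi\rangle,\quad\text{for all }\chi\text{ and }b.
\end{equation}
The case $b=0$ gives $\sigma_0\geq0$.

We claim that $\sigma_0\geq\sigma_w$. If not, choose $\chi'$ with $\sigma(\chi')<\min(\sigma_w,\sigma_0+1)$, and put $\chi=\chi'-\alpha_{I_w}$. The graded pieces of $L_\chi\otimes\Omega^{|I_w|}$ are the $L_{\chi+\alpha_I}$ with $|I|=|I_w|$. The piece $I=I_w$ has a class of slope
\[
h=\langle\chi,w\xi\rangle-\sigma_w+\sigma(\chi')<\langle\chi,w\xi\rangle.
\]
By \eqref{eq-Iw}, the slopes of every other piece are at least $\langle\chi,w\xi\rangle-\sigma_w+1+\sigma_0>h$. Hence the slope $h$ occurs in $\HH_w^\ast(L_\chi\otimes\Omega^{|I_w|})$. This contradicts \eqref{eq-weak} and proves the claim.

Now take $\chi=w\nu$. Then $\langle\chi,w\xi\rangle=\langle\nu,\xi\rangle$, and $\chi+\alpha_{I_w}=\lambda+\rho_\Psi$ by \eqref{eq-Iw}. By the claim and \eqref{eq-Iw}, the slopes of $\HH_w^\ast(L_{\chi+\alpha_I})$ are at least $\langle\nu,\xi\rangle$ for $I=I_w$, and at least $\langle\nu,\xi\rangle+1$ for all other $I\subset\Psi$. So only $I_w$ contributes to the slope $\langle\nu,\xi\rangle$ part of the spectral sequence of Proposition~\ref{prop-ss}. We conclude by Lemma~\ref{lem-abut}.
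\end{proof}

\subsection{The control theorem}

\begin{proof}[Proof of Theorem~\ref{thm-main}(1) and (2)]
The filtration of $X$ by the $\cU_c$ and \eqref{eq-BW} give a spectral sequence with first page $\bigoplus_{w\in W}\HH_w^\ast(L_{\lambda+\rho_\Psi})$, converging to $\HH^\ast(S,\cV_\kappa)$. By Theorem~\ref{thm-slopes}, the slopes of the term indexed by $w$ are at least $\langle w^{-1}\lambda+\rho,\xi\rangle$. Since $\xi$ is strictly dominant, this number is minimal exactly for $w\in W(\kappa)$, where it equals $\langle\nu,\xi\rangle$.

Thus $U_p$ has nonnegative slopes, and only the $w\in W(\kappa)$ contribute to slope $0$. By Theorem~\ref{thm-slopes}, the contribution of $w$ in degree $i$ is $\HH^i(\cM_w\otimes^L_{\Lambda,\nu}C)$. This proves (2) for $\cM_w$, and (1) is a special case.

For $\cN_w$, we apply the mirror argument to $L_{-\lambda+\rho_\Psi}$. The slope bound for $w$ is again $\langle w^{-1}\lambda+\rho,\xi\rangle$, and $|I_w^-|=r-d+\ell(w)$. By Serre duality on the fibres of $X\to S$, the cohomology of this line bundle, with the boundary twist of the mirror theory, is $\RG(S,\cV_\kappa^{\mathbf D})[d-r]$. The two shifts add up to the one in the definition of $\cN_w$.
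\end{proof}

\subsection{The duality pairing}

\begin{proof}[Proof of Theorem~\ref{thm-main}(3)]
It remains to compare the pairing of Theorem~\ref{thm-dual} with Serre duality when $W(\kappa)=\{w\}$. The sections $s_w$ of $\cL_{w\nu}$ and $\cL_{-w\nu}$ are inverse to each other, and the changes of level in the two theories are adjoint. So the specialization of the pairing at $\nu$ is the cup product between the ordinary summands of $P_w(w\nu)$ and $P_w^-(-w\nu)$, followed by the \'etale trace.

The spectral sequences of Proposition~\ref{prop-ss} are multiplicative. The wedge product pairs the graded piece of $\Omega^\bullet$ indexed by $I_w$ with the one indexed by $I_w^-=\Psi\setminus I_w$. Under Theorem~\ref{thm-slopes}, the pairing is therefore given, up to sign, by the cup product
\[
\HH_w^i(L_{\lambda+\rho_\Psi})\times\HH_w^{-,r-i}(L_{-\lambda+\rho_\Psi})\to\HH^r(X,\Omega_X^r),
\]
followed by the linear form on $\HH^r(X,\Omega_X^r)=\HH^{2r}(X,\qq_p)\otimes C$ induced by the \'etale trace.

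This linear form is a nonzero multiple of the trace of Serre duality, by a constant depending only on $r$. Indeed, this is clear for $\mathbb P^r$. Each component of $X$ has a finite map to $\mathbb P^r$, and pull-back multiplies both traces by the degree. Finally, the local and global cup products agree, exactly as in the proof of Theorem~\ref{thm-dual}.
\end{proof}

\section{The modular curve}\label{sec-curve}

Let $G=\mathrm{GL}_2$ and $t=\mathrm{diag}(p,1)$, take tame level $\Gamma_1(N)$, and consider the usual theory. The group $K_1$ is conjugate to $\Gamma_0(p^2)$, and $X=S$. The algebra $\Lambda$ has one more variable than in \cite{BP1}, which accounts for twists. Let $\mathfrak X$ be the $p$-adic completion of the modular curve of level prime to $p$, and $\mathfrak X^{\ord}$ its ordinary locus.

\begin{prop}
For $w=1$, the complexes $\cM_1$ and $\cN_1[1]$ are finite projective $\Lambda$-modules. If $V_\kappa\simeq\omega^k$ with $k\geq3$, then the lattice $\cM_1\otimes_{\Lambda,\nu}O_C$ in $e\HH^0(S,\omega^k)$ is homothetic to $e(T_p)\HH^0(\mathfrak X,\omega^k)\otimes O_C$. Up to homothety, $\cN_1[1]\otimes_{\Lambda,\nu}O_C$ is the dual lattice.
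\end{prop}

\begin{proof}
Here $Z_1=\Omega_1$ is a closed unit disc. The operator $U^n$ factors through restriction to $Z_1(tK_1)^n$, and these opens decrease to a residue class of $\mathbb P^1(\qq_p)$. By \cite[\S III.3]{S3}, the preimage of this class is the closure of the part $Y$ of the ordinary locus where the appropriate subgroup is multiplicative. The sheaf $\F_p$ is overconvergent, and $L_\chi^+/p^n$ is almost so. We may therefore compute ordinary parts on $Y$.

Dividing by the \'etale subgroup identifies $Y$ with the generic fibre of $\mathfrak X^{\ord}$. The correspondence becomes that of \cite[\S4.2]{BP1}, in which $p_1$ is a lift of Frobenius. Over $Y$ the lattice $L_\chi^+$ is, up to a scalar, the one given by $\mathfrak X^{\ord}$, because the Hodge--Tate map is surjective on the ordinary locus.

At level $\Gamma$, the space $Y$ is an affinoid curve, so $\HH^2(Y_\ket,\F_p)=0$. The operator $U$ kills $\HH^0(Y_\ket,\F_p)$, since $p_1$ has degree $p$ and is bijective on connected components. Thus $\cM_1\otimes^L\Lambda_1$ is a perfect complex over an Artinian ring, concentrated in degree $0$. It is therefore a projective module, and so is $\cM_1$. The assertion for $\cN_1$ follows by duality.

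We have $L_\nu\simeq\omega^{k-2}$. By Faltings' computation for smooth affine formal schemes (\cite[\S8]{BMS}, and \cite{DY} in the logarithmic case), the isomorphism \eqref{eq-HT} almost identifies $\HH^1(Y,L_\nu^+\otimes\widehat\oscr^+)$ modulo torsion with a scalar multiple of $\HH^0(\mathfrak X^{\ord}_{O_C},\omega^k)$. It takes $U$ to the usual operator $U_p$.

As in Lemma~\ref{lem-abut}, the torsion-free module $\cM_1\otimes_{\Lambda,\nu}O_C$ is almost a direct summand of this quotient. On it $U^{n!}$ tends to $1$, and on the complement $U^{n!}$ tends to $0$. So it is almost equal to a scalar multiple of $e(U_p)\HH^0(\mathfrak X^{\ord},\omega^k)\otimes O_C$. Both lattices are finite free, so they are equal. By the control theorem of \cite{BP1}, the second one is the classical lattice for $k\geq3$. The last assertion follows from Theorem~\ref{thm-main}(3).
\end{proof}

\end{document}
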